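\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\def\R{\mathbb{R}}
\def\H{\mathcal{H}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{thm}{Theorem}
\newtheorem{definition}{Definition}

\title{Generic Regularity for the Free Boundary of the $p$-harmonic Obstacle Problem, $1<p<\infty$.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $1<p<\infty$, let $f$ be smooth and positive, and let $u^t\ge 0$ solve
$$
\dv\left(|\nabla u^t|^{p-2}\nabla u^t\right)=f\chi_{\{u^t>0\}}\quad\textrm{in }D\subset\R^n
$$
with boundary values $g+t$. We prove that, for almost every $t>0$, the free boundary is a $C^\infty$ hypersurface outside a closed set of zero $(n-2)$-dimensional Hausdorff measure. In the plane the free boundary is therefore smooth for an open and dense set of positive boundary values. This is Schaeffer's conjecture for the $p$-Laplacian in two dimensions. The proof uses neither a Weiss-type formula nor a classification of blow-ups.
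\end{abstract}

\section{Introduction.}
The subject of this article is the $p$-harmonic obstacle problem
\begin{equation}\label{main}
\begin{array}{ll}
\Delta_pu:=\dv\left(|\nabla u|^{p-2}\nabla u\right)=f\chi_{\{u>0\}},\quad u\ge0 & \textrm{ in }D,\\
u=g\ge 0 & \textrm{ on }\partial D.
\end{array}
\end{equation}
Here $D\subset\R^n$ is bounded and open, $n\ge2$, $1<p<\infty$, and $f\in C^\infty(\overline D)$ is positive. Solutions arise by minimizing $\int_D\frac1p|\nabla u|^p+fu$ among non-negative functions. We write $\Omega=\{u>0\}$, $\Gamma=\partial\Omega\cap D$ and $q=p/(p-1)$. A point of $\Gamma$ is \emph{regular} if one of its blow-ups is a half-space solution $\frac1q(x\cdot e)_+^q$, $|e|=1$. The remaining points form the \emph{singular set} $\Sigma$.

The singular set can be as large as the free boundary. For example, in an annulus there is a radial solution that vanishes only on a sphere. For $p=2$, where the structure of $\Sigma$ is described in \cite{Caff}, it can also be a Cantor set \cite{Sch2}. Schaeffer \cite{Sch1} conjectured that singular points do not occur for generic data. Monneau \cite{Mon} proved this in the plane. Figalli, Ros-Oton and Serra \cite{FRS} proved it for $n\le4$ and $f=1$, and showed that $\H^{n-4}(\Sigma)=0$ generically in higher dimensions. These proofs start from the fact that blow-ups at singular points are quadratic polynomials, and they depend on monotonicity formulas for the Laplacian.

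For $p\ne2$ these tools are missing. The growth of solutions was determined in \cite{KKPS}, and $\Gamma$ has locally finite $\H^{n-1}$-measure \cite{LS,ZZ}. Andersson \cite{And} introduced a flatness improvement argument for $p>2$ and $f=1$ in order to obtain regularity of $\Gamma$ near $\H^{n-1}$-almost every point. See \cite{FKR} for the rather different problem with a non-zero obstacle. We know of no earlier generic regularity theorem for (\ref{main}) with $p\neq 2$.

We call $\{u^t\}_{0<t<1}\subset C(\overline D)$ an \emph{increasing family} if each $u^t$ solves (\ref{main}), the boundary values $g^t\in C(\partial D)$ depend continuously on $t$, and
\begin{equation}\label{incr}
g^{t'}-g^t\ge t'-t\quad\textrm{on }\partial D\quad\textrm{ for }t'>t.
\end{equation}
The model case is $g^t=g+t$. Our main theorem is

\vspace{2mm}
\noindent{\bf Theorem \ref{MainResult}.} {\sl Let $1<p<\infty$ and let $u^t$ be an increasing family, with free boundaries $\Gamma^t$ and singular sets $\Sigma^t$.
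\begin{enumerate}
\item For every $t$ the set $\Sigma^t$ is compact and $\Gamma^t\setminus\Sigma^t$ is a $C^\infty$ hypersurface.
\item If $J\subset(0,1)$ is compact and $\Sigma_J=\bigcup_{t\in J}\Sigma^t$, then $|\{\dist(\cdot,\Sigma_J)<s\}|\le Cs$ for $0<s<1$.
\item $\H^{n-2}(\Sigma^t)=0$ for almost every $t$.
\end{enumerate}
In particular, if $n=2$ then $\Gamma^t$ is smooth for almost every $t$.}
\vspace{2mm}

The annulus shows that the second statement is sharp. We do not claim that the exponent $n-2$ in the third is sharp, and for $p=2$, $f=1$, the result of \cite{FRS} is stronger. Nor do we decide whether the contact set has density zero at every singular point.

As in \cite{Mon,FRS}, we show that the union of the singular sets is small and that singular points disappear at a superlinear rate. Both steps need a new proof, since we do not know what the blow-ups are. We base them on the function
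$$
P=\frac{|\nabla u|^p}{qfu},
$$
which equals $1$ for half-space solutions. A gradient bound of the type found by Modica \cite{Mod} (see also \cite{CGS}) gives $P\le1+Cu^{1/q}$. This has two consequences.

First, a smoothed version of the area of $\Gamma^t$ is almost decreasing \emph{in the parameter $t$}, and its rate of decrease controls $1-P$. This resembles the loss of area in a mean convex flow \cite{White}. We show that $1-P$ is bounded from below when the solution lifts off from a singular point. Each singular point thus costs a definite amount of area at every scale, which gives the second statement.

Secondly, $u^{1/p}$ is almost a subsolution of the linearized equation, and it is a strict subsolution where $P<1$. We use this to show that the speed of the free boundary is infinite at every singular point where the contact set is not already thin.

The paper is organized as follows. Section \ref{sec:reg} contains known results and some identities. In Section \ref{sec:flat} we treat flat free boundaries. The gradient bound is proved in Section \ref{sec:grad}. Section \ref{sec:speed} is about the speed of the free boundary and Section \ref{sec:area} about the area. Theorem \ref{MainResult} is proved in Section \ref{sec:generic}.

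\subsection{Notation.}
\begin{enumerate}
\item $x=(x',x_n)$, $B_r^+=B_r(0)\cap\{x_n>0\}$, and $\Delta'$ is the Laplacian in $x'$.
\item To a solution $u$ we associate $v=(qu)^{1/q}$ and $\rho=|\nabla u|$. Thus $fP=|\nabla v|^p$ in $\Omega$. Indices on $u$ are inherited by $v$, $P$, $\Omega$ and $\Gamma$.
\item Where $\rho>0$ we write $\nu=\nabla u/\rho$ and $\nabla_\top=\nabla-\nu\partial_\nu$.
\item $A(\xi)=|\xi|^{p-2}I+(p-2)|\xi|^{p-4}\xi\otimes\xi$. The linearized operator is $Lw=\dv(A\nabla w)$ with $A=A(\nabla u)$.
\item $u_{x^0,r}(x)=f(x^0)^{1-q}r^{-q}u(x^0+rx)$. It has right hand side $f(x^0+rx)/f(x^0)$, and $P$ is invariant under this rescaling. A blow-up at $x^0$ is a locally uniform limit of $u_{x^0,r_j}$ with $r_j\to0$.
\end{enumerate}

\section{Regularity and known results.}\label{sec:reg}

By a \emph{solution} in an open set we mean from now on a non-negative $u\in W^{1,p}_{loc}$ with
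$$
f\chi_{\{u>0\}}\le\Delta_pu\le f.
$$
This includes the solutions of (\ref{main}). A \emph{global solution} is a solution in $\R^n$ with $f\equiv1$.

\begin{lem}\label{known}
Let $u$ be a solution.
\begin{enumerate}
\item There is a $\beta>0$ such that $u\in C^{1,\beta}_{loc}$, with bounds depending only on $n$, $p$, $\sup u$, $\sup f$ and the distance to the boundary. Moreover $u$ is smooth in $\{\rho>0\}\subset\Omega$.
\item Let $G$ be bounded and open, let $u$ and $w\ge0$ be continuous in $\overline G$, and let $w\in W^{1,p}_{loc}(G)$. If $\Delta_pw\le f$ in $G$ and $u\le w$ on $\partial G$, then $u\le w$ in $G$. If $\Delta_pw\ge f$ in $G\cap\{w>0\}$ and $w\le u$ on $\partial G$, then $w\le u$ in $G$.
\item If $x^0\in\overline\Omega$ and $u$ is a solution in $B_r(x^0)$, then $\sup_{B_r(x^0)}u\ge cr^q$, where $c=c(n,p,\inf f)>0$.
\item A locally bounded sequence of solutions, with $f_j\to f>0$ locally uniformly, has a subsequence that converges in $C^1_{loc}$ to a solution. Limits of free boundary points are free boundary points.
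\end{enumerate}
\end{lem}

The first statement is from \cite{DiB,Tolk}, together with Schauder theory. The second is the weak comparison principle, applied in the set where the conclusion fails. The third follows by comparison with $c|x-y|^q$, see \cite{KKPS}. The fourth is a consequence of the first and the third.

If $\phi$ is smooth and $\nabla\phi\ne0$, then
\begin{equation}\label{veq}
\Delta_p\Big(\frac1q\phi_+^q\Big)=\left(|\nabla\phi|^p+\phi\Delta_p\phi\right)\chi_{\{\phi>0\}}.
\end{equation}
In particular $|\nabla v|^p+v\Delta_pv=f$ in $\{\rho>0\}$.

\begin{lem}
Let $u$ be a solution, $\phi\in C^2$ and $\lambda=\min(1,p-1)$. In $\{\rho>0\}$ we have
\begin{align}
L\phi(u)&=(p-1)\left(f\phi'(u)+\rho^p\phi''(u)\right),\label{Lphi}\\
L\rho^p&\ge p\left(\partial_\nu\rho^{p-1}\right)^2+p\rho^{p-1}\partial_\nu f,\label{Lrhop}\\
L\rho&\ge\lambda\rho^{p-1}|D\nu|^2+\partial_\nu f,\label{Lrho}\\
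\dv A&=(p-2)\left(f\rho^{-1}\nu+2\rho^{p-3}\nabla_\top\rho\right).\label{divA}
\end{align}
If $\xi\in C^\infty_c(B_1)$, $0\le\xi\le1$, and $\rho$, $f$, $|\nabla f|$ are bounded in $B_1$, then
\begin{equation}\label{bump}
L(\xi^2\rho)\ge-C_1\quad\textrm{ in }B_1\cap\{\rho>0\},
\end{equation}
where $C_1$ depends only on $n$, $p$, $\xi$ and these bounds.
\end{lem}
\textsl{Proof:} Since $A\nabla u=(p-1)\rho^{p-2}\nabla u$ we have (\ref{Lphi}). Differentiating the equation gives $L\partial_ku=\partial_kf$. Therefore
$$
L\rho^p=p\,|A^{1/2}D^2uA^{1/2}|^2+p\rho^{p-1}\partial_\nu f.
$$
The $(\nu,\nu)$ entry of $A^{1/2}D^2uA^{1/2}$ is $\partial_\nu\rho^{p-1}$, and (\ref{Lrhop}) follows. Next,
$$
\partial_\nu f=\sum_k\nu_kL(\rho\nu_k)=L\rho-\rho\sum_kA\nabla\nu_k\cdot\nabla\nu_k,
$$
which gives (\ref{Lrho}). For (\ref{divA}) we differentiate $A=\rho^{p-2}I+(p-2)\rho^{-2}(\rho^{p-2}\nabla u)\otimes\nabla u$ and use the equation.

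Finally, $\partial_\nu\rho^{p-1}=f-\rho^{p-1}\dv\nu$ and $\nabla_\top\rho=\rho\,\partial_\nu\nu$. Hence $|A\nabla\rho|+\rho|\dv A|\le C(1+\rho^{p-1}|D\nu|)$ and
$$
L(\xi^2\rho)\ge\lambda\xi^2\rho^{p-1}|D\nu|^2-C\xi\rho^{p-1}|D\nu|-C\ge-C_1.
$$
\qed

\section{Flat free boundaries.}\label{sec:flat}

For $p>2$ and $f=1$ a flatness theorem appears in \cite{And}. We need one for all $p$, and give a proof that follows the method of De Silva \cite{DS} and De Silva and Savin \cite{DSS}.

\begin{definition}
A solution in $B_1$ is $\delta$-flat in the direction $e$ if $0\in\Gamma$, $f(0)=1$, $|\nabla f|\le\delta^2$ and
$$
(x\cdot e-\delta)_+\le v\le(x\cdot e+\delta)_+\quad\textrm{ in }B_1.
$$
\end{definition}

\begin{lem}\label{barrier}
Let $\ell$ be an affine function of $x'$, $M>0$, $|z'|\le1$, and
$$
\Theta(x)=M\left(|x'-z'|^2-nx_n^2\right)-x_n,\qquad\phi^\pm=x_n+\delta(\ell\pm\Theta),\qquad w^\pm=\tfrac1q(\phi^\pm)_+^q.
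$$
If $\delta>0$ is small, depending only on $n,p,M$ and a bound for the coefficients of $\ell$, then $\Delta_pw^+\le1-\delta/2$ in $B_2$ and $\Delta_pw^-\ge1+\delta/2$ in $B_2\cap\{w^->0\}$.
\end{lem}
\textsl{Proof:} By (\ref{veq}), in $\{\phi^\pm>0\}$ the function $\Delta_pw^\pm$ equals
$$
1\pm\delta\left[p\Theta_n+x_n(\Delta'\Theta+(p-1)\Theta_{nn})\right]+O(\delta^2).
$$
The bracket is $-p-2Mx_n(2n(p-1)+1)$, and $x_n\ge-C\delta$ in this set. \qed

\begin{lem}\label{linear}
Suppose that $|g|\le1$ and
$$
\mathcal Lg:=\Delta'g+(p-1)g_{nn}+\frac p{x_n}g_n=0\quad\textrm{ in }B_1^+.
$$
Then there is an affine function $\ell$ of $x'$, with coefficients bounded by $C_0=C_0(n,p)$, such that $|g-\ell|\le C_0|x|^2$ in $B_{1/4}^+$.
\end{lem}
\textsl{Proof:} Since $\mathcal Lx_n^{1-q}=0$, the maximum principle holds for bounded functions without any condition on $\{x_n=0\}$. We use Brandt's reflection argument \cite{Brandt}. Let $z\in B^+_{3/4}$, $i<n$, $r=1/8$, and let $x^*$ be the reflection of $x$ in $\{x_i=z_i\}$. We have $\mathcal L|x-z|^2\le C$. For large $C'$ the maximum principle in $B_r(z)\cap\{x_n>0,\ x_i>z_i\}$ therefore gives
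$$
|g(x)-g(x^*)|\le2r^{-2}|x-z|^2+C'(x_i-z_i)(r-x_i+z_i).
$$
Thus $|g_i(z)|\le C$. The same argument for $g_i$ bounds the second derivatives in $x'$ in $B_{1/2}^+$. The equation now shows that $(x_n^qg_n)_n=O(x_n^q)$. The limit of $x_n^qg_n$ as $x_n\to0$ is zero because $g$ is bounded. Hence $|g_n|\le Cx_n$, and the lemma follows. \qed

\begin{prop}\label{improve}
There are $\delta_0>0$, $\theta\in(0,1/16)$ and $C$, depending only on $n$ and $p$, with the following property. If $u$ is $\delta$-flat in the direction $e$ and $\delta\le\delta_0$, then $u_{0,\theta}$ is $\delta/2$-flat in a direction $e'$ with $|e'-e|\le C\delta$.
\end{prop}
\textsl{Proof:} It is enough to prove the conclusion along a subsequence of any sequence $u_j$ that is $\delta_j$-flat in the direction $e_n$, with $\delta_j\to0$. On compact subsets of $B_1^+$ we have $v_j\to x_n$ in $C^1$, with bounded $C^{1,\beta}$ norms. By (\ref{veq}) the functions $g_j=(v_j-x_n)/\delta_j$ solve
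$$
v_jA(\nabla v_j):D^2g_j+b_j\cdot\nabla g_j=(f_j-1)/\delta_j,\qquad b_j\to pe_n,
$$
with locally uniformly H\"older continuous coefficients. So a subsequence converges locally uniformly in $B_1^+$ to a function $g$ as in Lemma \ref{linear}. Let $\ell$ be given by that lemma and let $C_2=9C_0+2$. We claim that for large $j$
\begin{equation}\label{trap}
\left(x_n+\delta_j(\ell-C_2\theta^2)\right)_+\le v_j\le\left(x_n+\delta_j(\ell+C_2\theta^2)\right)_+\quad\textrm{ in }B_\theta.
\end{equation}

Let $M=(2+\sup_{B_1}|\ell|)/\theta^2$ and choose $\eta\in(0,\theta)$ with $nM\eta^2+\eta\le\theta^2/2$. At points $z\in B_\theta$ with $z_n\ge\eta$ the claim follows from the convergence. If $z_n\le-\eta$ then all three functions vanish. If $|z_n|<\eta$ we work in
$$
Z=\{|x'-z'|<\theta,\ |x_n|<\eta\}\subset B_{3\theta}
$$
and use Lemma \ref{barrier} with $\ell\pm(9C_0+1)\theta^2$ in place of $\ell$. We have $\phi^-_+\le v_j\le\phi^+_+$ on $\partial Z$. Indeed, this holds on the side by flatness and the choice of $M$, on the top by the convergence of $g_j$, and on the bottom since $v_j=\phi^-_+=0$ there. By comparison it holds at $z$, where $|\Theta|\le\theta^2$. This proves (\ref{trap}).

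Since $0\in\Gamma_j$, (\ref{trap}) forces $|\ell(0)|\le C_2\theta^2$. Let $e'$ be the unit vector in the direction of $e_n+\delta_j\nabla\ell$, a vector of length $1+O(\delta_j^2)$. Then $v_j$ lies between $(x\cdot e'\mp3C_2\theta^2\delta_j)_+$ in $B_\theta$. It remains to fix $\theta$ with $3C_2\theta\le1/2$. \qed

\begin{cor}\label{regular}
\begin{enumerate}
\item Near a regular point, $\Gamma$ is a $C^\infty$ hypersurface that consists of regular points.
\item Let $u_j\to u$ locally uniformly, $f_j\to f$ in $C^1_{loc}$, $x^j\in\Gamma_j$ and $x^j\to x^0$. If $x^0$ is regular for $u$, then $x^j$ is regular for $u_j$ when $j$ is large.
\item If $u$ is a global solution, $0\in\Gamma$, and $u_{0,R_j}$ tends to a half-space solution for some $R_j\to\infty$, then $u$ is a half-space solution.
\end{enumerate}
\end{cor}
\textsl{Proof:} Suppose that $0\in\Gamma$, $f(0)=1$, $\nabla f$ is small, and $u$ is uniformly close to a half-space solution in $B_2$. By the third statement of Lemma \ref{known}, $u$ is then $\delta$-flat with $\delta$ small. The same is true after translation to nearby free boundary points. Iterating Proposition \ref{improve} at these points gives the second and third statements, and shows that $\Gamma$ is locally a $C^{1,\alpha}$ graph of regular points.

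Let $x\in\Omega$ be at distance $d$ from $\Gamma$. In $B_{d/2}(x)$ the function $v$ differs by $O(d^{1+\alpha})$ from an affine function with non-zero slope. Interior estimates then show that $v\in C^{1,\alpha}(\overline\Omega)$ locally, with $|\nabla v|^p=f$ on $\Gamma$.

For the higher regularity we use the hodograph transform, as is done for the Alt-Phillips problem in \cite{CT}. Assume that $\partial_nv>0$, let $y=(x',v(x))$ and write $x_n=\phi(y)$. Then $\phi$ is $C^{1,\alpha}$ up to $\{y_n=0\}$, and the equation becomes
$$
\dv\left(y_n^q\left[DG(\nabla\phi)+Fe_n\right]\right)=0,\qquad G(z)=\frac{(1+|z'|^2)^{p/2}}{p\,z_n^{p-1}},
$$
where $F(y)=\int_0^1\mu^{q-1}f(y',\phi(y',\mu y_n))\,d\mu$. The bracket is bounded, so the natural boundary condition holds on $\{y_n=0\}$. The matrix $D^2G$ is positive definite near the positive $z_n$-axis. By the Caccioppoli inequality for difference quotients, $\phi_i$, $i<n$, is a finite energy solution of
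$$
\dv\left(y_n^q\left[D^2G(\nabla\phi)\nabla\phi_i+F_ie_n\right]\right)=0
$$
with the natural boundary condition. By \cite[Theorem 1.1]{TTV}, finite energy solutions of $\dv(y_n^a[\mathsf A\nabla w+\mathsf F])=0$ with this boundary condition are $C^{k+1,\alpha}$ up to $\{y_n=0\}$, provided that $a>-1$, $\mathsf A$ is symmetric and uniformly elliptic, and $\mathsf A,\mathsf F\in C^{k,\alpha}$.

Thus $\phi\in C^{k+1,\alpha}$ implies $\phi_i\in C^{k+1,\alpha}$ for $i<n$, and so $S=\sum_{i<n}\partial_i[G_i(\nabla\phi)]\in C^{k,\alpha}$. Integrating the equation in $y_n$ gives
$$
\partial_n\left[G_n(\nabla\phi)+F\right]=-S+q\int_0^1\mu^qS(y',\mu y_n)\,d\mu.
$$
Hence $\phi_{nn}\in C^{k,\alpha}$ and $\phi\in C^{k+2,\alpha}$. By induction $\phi\in C^\infty$. \qed

\begin{lem}\label{halfspace}
Let $u$ be a global solution with $0\in\Gamma$ and $v\le(x_n+c)_+$ for some $c\ge0$. Then $v=(x_n)_+$.
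\end{lem}
\textsl{Proof:} Assume first that $c=0$. At a point where $v=x_n>0$ we have $\nabla v=e_n$, and the strong maximum principle applies to $x_n-v$ near that point. So either $v=(x_n)_+$ or $v<x_n$ throughout $\{x_n>0\}$. In the second case we use Lemma \ref{barrier} with $M=1$, $z'=0$ and $\ell=-1/2$ in $Z=\{|x'|<1,\ |x_n|<\eta\}$, where $n\eta^2+\eta\le1/2$. For small $\delta$ we have $v\le\phi^+_+$ on $\partial Z$, and hence in $Z$. Then $v$ vanishes near the origin, which is a contradiction.

If $c>0$, the first case shows that $v_{0,R}\to(x_n)_+$ as $R\to\infty$, and we apply Corollary \ref{regular}. \qed

\vspace{2mm}
When we apply this lemma we will use the following remark. If a global solution vanishes on a hyperplane then so does its gradient. Setting it equal to zero on one side of the hyperplane therefore produces another global solution.

\section{A gradient bound and blow-ups.}\label{sec:grad}

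From now on $u^t$ is an increasing family and $t\in I=[t_1,t_2]\subset(0,1)$. Constants may depend on the family and on $I$, but not on $t\in I$. By comparison,
$$
0\le u^{t'}-u^t\le\sup_{\partial D}(g^{t'}-g^t)\quad\textrm{ for }t'>t.
$$
So $t\mapsto u^t$ is non-decreasing, and it is continuous into $C(\overline D)\cap C^1_{loc}(D)$. Since $g^{t_1}\ge t_1$, there is an $s_0>0$ such that $E=\{v^{t_1}\le s_0\}$ is a compact subset of $D$. For $t\in I$ the set $\{v^t\le s_0\}$ is contained in $E$, and $|\nabla u^t|\le C$ on $E$.

\begin{prop}\label{modica}
There is a constant $K$ such that, for all $t\in I$,
\begin{equation}\label{Pbound}
P^t\le1+Kv^t\quad\textrm{ in }\{0<v^t\le s_0\}.
\end{equation}
\end{prop}
\textsl{Proof:} We drop the index $t$. Let $\Phi(u)=v^q(1+Kv)$, where $v=(qu)^{1/q}$. We take $K$ so large that $\rho^p<f\Phi(u)$ on $\{v=s_0\}$. Let $\delta\ge0$ be the least number such that
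$$
W=\rho^p-f\Phi(u+\delta)\le0\quad\textrm{ in }\{v\le s_0\}.
$$
We have to show that $\delta=0$. If not, then $W$ attains the value $0$ at some point, and there $v<s_0$ and $\rho>0$. At this point $\nabla W=0$ and $LW\le0$.

We evaluate $\Phi$ and its derivatives at $u+\delta$, and put $\omega=K(q(u+\delta))^{1/q}$ and $Y=\rho^{p-1}$. Then
$$
\Phi'=q+(q+1)\omega,\qquad\Phi\Phi''=(q+1)\omega(1+\omega),
$$
and consequently
\begin{equation}\label{ode}
\frac{(\Phi')^2}q-\Phi'-\Phi\Phi''=\frac{q+1}q\,\omega^2.
\end{equation}
From $W=0$ and $\nabla W=0$ we get
$$
\partial_\nu\rho^{p-1}=\frac{f\Phi'}q+\frac{Y\partial_\nu f}{qf},\qquad\nabla_\top\rho=\frac{\rho\nabla_\top f}{pf}.
$$
Together with (\ref{Lrhop}), (\ref{Lphi}) and (\ref{divA}) this gives
\begin{align*}
L\rho^p&\ge\frac{p-1}qf^2(\Phi')^2+\Big(\frac{2(p-1)}q\Phi'+p\Big)Y\partial_\nu f,\\
L(f\Phi)&=(p-1)f^2(\Phi'+\Phi\Phi'')+2(p-1)\Phi'\,Y\partial_\nu f+\Phi Lf,\\
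\Phi Lf&=(p-2)Y\partial_\nu f+O(Y^2).
\end{align*}
The total coefficient of $Y\partial_\nu f$ in $LW$ is $2-2\Phi'/q=-2(q+1)\omega/q$. By (\ref{ode}),
$$
LW\ge c\,\omega^2-C\omega Y-CY^2,
$$
where $c>0$ and $C$ do not depend on $K$.

Now $Y\le C$, and also $Y=(f\Phi)^{1/q}\le C(1+\omega)^{1/q}\omega/K$. We use the first bound if $\omega\ge\sqrt K$ and the second otherwise, and find that $Y\le C\omega/\sqrt K$. So $LW>0$ if $K$ is large, which is a contradiction. \qed

\vspace{2mm}
We decrease $s_0$ so that $Ks_0\le1$. Then there is a $\Lambda$ such that $\min(v^t,s_0)$ is $\Lambda$-Lipschitz for all $t\in I$. In particular, let $t_j\in I$, $r_j\to0$ and $v^{t_j}(x^j)\le Cr_j$. Then a subsequence of $u^{t_j}_{x^j,r_j}$ converges in $C^1_{loc}$ to a global solution with $P\le1$. The case of equality is rigid, as in \cite{CGS}.

\begin{lem}\label{rigid}
Let $u$ be a global solution with $P\le1$, and let $P(y)=1$ at some $y\in\Omega$. Then the component of $\Omega$ that contains $y$ is a half-space $\{x\cdot e+c>0\}$, $|e|=1$, and $v=x\cdot e+c$ in it.
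\end{lem}
\textsl{Proof:} Let $Q=qu-\rho^p\ge0$ and $m=\partial_\nu\rho^{p-1}$. Where $\rho>0$, (\ref{Lphi}) and (\ref{Lrhop}) give
$$
LQ\le p(1-m^2)\le2p(1-m)=\frac{2p}{q\rho}\partial_\nu Q.
$$
By the strong maximum principle, $\{Q=0\}$ is open and closed in $\Omega$. So $|\nabla v|=1$ in the component, and (\ref{veq}) shows that $\Delta v=0$ there. Hence $|D^2v|^2=\frac12\Delta|\nabla v|^2=0$. The function $v$ is thus affine in the component, and it vanishes on its boundary. \qed

\section{The speed of the free boundary.}\label{sec:speed}

We do not know that $u^t$ is differentiable in $t$, and make the following definition.

\begin{definition}
Let $a,b\ge0$ and $t\in[t_1,t_2)$. The family has speed $(a,b)$ in the set $B$ at time $t$ if
$$
\liminf_{h\downarrow0}\ \inf_B\left(\frac{u^{t+h}-u^t}h-a(v^t)^{q-1}-b|\nabla u^t|\right)\ge0.
$$
\end{definition}

\begin{lem}\label{speed}
There is an $a>0$ such that the family has speed $(a,0)$ in $\{v^t\le s_0\}$ at each time $t\in[t_1,t_2)$. Moreover, for $t_1\le t<t'\le t_2$,
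\begin{equation}\label{lift}
v^{t'}(x)\ge\min\big(s_0,a(t'-t)\big)-\Lambda\dist(x,\Omega^t).
\end{equation}
\end{lem}
\textsl{Proof:} Write $u=u^t$ and let $c=1/\sup u^{t_2}$. By (\ref{incr}) and comparison, $u^{t+h}\ge(1+ch)u$ in $D$. For $\delta>0$ let
$$
\psi(u)=(qu+\delta)^{1/p}-\delta^{1/p}+\big((q-1)K+1\big)u.
$$
In $\{0<v\le s_0\}$ the bound (\ref{Pbound}) gives
$$
f\psi'+\rho^p\psi''\ge f\left[-(q-1)(qu+\delta)^{-1/q}Kv+(q-1)K+1\right]\ge f.
$$
Let $w=u+ah\psi(u)$. If $h$ is small, depending on $\delta$, then in $\{0<v<s_0\}$
$$
\Delta_pw=f+(p-1)ah\left(f\psi'+\rho^p\psi''\right)+O(h^2)\ge f.
$$
We have $v^{q-1}-\delta^{1/p}\le\psi(u)\le v^{q-1}+Cu$. So we can choose $a$, independent of $\delta$, such that $a\psi(u)\le cu$ on $\{v=s_0\}$. By comparison, $u^{t+h}\ge w$ in $\{v\le s_0\}$. The first statement follows, since $\delta$ is arbitrary.

If $y\in\Omega^t$, then the continuous function $\tau\mapsto v^\tau(y)$, $\tau\ge t$, has lower right derivative at least $a$ as long as it is below $s_0$. So $v^{t'}(y)\ge\min(s_0,a(t'-t))$, and (\ref{lift}) follows from the Lipschitz bound. \qed

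\vspace{2mm}
In particular, no point lies on $\Gamma^t$ for two different values of $t$. At singular points the linear rate in (\ref{lift}) can be improved.

\begin{prop}\label{clean}
Let $t_0\in[t_1,t_2)$, $x^0\in\Sigma^{t_0}$ and $\epsilon>0$. Then there is an $r>0$ such that
$$
u^t(x)>0\quad\textrm{ whenever }\quad|x-x^0|<r\ \textrm{ and }\ t>t_0+\epsilon|x-x^0|.
$$
\end{prop}
\textsl{Proof:} Suppose first that every blow-up of $u^{t_0}$ at $x^0$ has the form $\frac1q|x\cdot e|^q$. No blow-up then vanishes in a ball, so $\dist(x,\Omega^{t_0})=o(|x-x^0|)$. The conclusion follows from (\ref{lift}).

In the rest of the proof $u_0=\lim u^{t_0}_{x^0,r_j}$ is a blow-up that is not of this form. Multiplying $u^t$ and $f$ by constants, which only changes the constants in the estimates above, we may assume that $f(x^0)=1$.

\vspace{1mm}
\noindent\emph{Step 1: $P_0<1$ near the origin.} Suppose that $P_0=1$ at points arbitrarily close to the origin. By Lemma \ref{rigid} these points lie in components of $\Omega_0$ that are half-spaces, and there are at most two such components. After a rotation we therefore have $v_0=x_n$ in $\{x_n\ge0\}$. The global solution $u_0\chi_{\{x_n<0\}}$ is at most $\frac1q(-x_n)_+^q$, because $v_0$ is $1$-Lipschitz. If the origin is on its free boundary, then $v_0=|x_n|$ by Lemma \ref{halfspace}, which we have excluded. If not, then $v_0=(x_n)_+$ near the origin, and $x^0$ is regular by Corollary \ref{regular}. This is also excluded.

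After multiplying the $r_j$ by a constant and passing to a subsequence, we may assume that $P_0<1$ in $\Omega_0\cap\overline{B_1}$ and that $r_{j+1}\le r_j/2$.

\vspace{1mm}
\noindent\emph{Step 2: A strict subsolution.} Fix $\eta\in(0,1)$. By compactness and $C^1$ convergence there are $\gamma>0$, $\kappa_j\to0$ and $\tau_j>0$ with the following property. For large $j$ and $t_0\le t\le t_0+\tau_j$, the solution $u=u^t_{x^0,r_j}$ and its right hand side $f$ satisfy in $\overline{B_1}$
$$
v\le2,\qquad|f-1|+|\nabla f|\le\kappa_j,\qquad P\le1+\kappa_jv,\qquad P\le1-\gamma\ \textrm{ where }v\ge\eta.
$$
Let $\zeta$ be smooth, $0\le\zeta\le2\eta$, and $\zeta(v)=v$ for $v\le\eta$. For $0<c\le1/4$ put
$$
\psi_0=v^{q-1}\big(1-2c\eta+c\zeta(v)\big),\qquad\textrm{so that}\qquad(1-2c\eta)v^{q-1}\le\psi_0\le v^{q-1}.
$$
By (\ref{Lphi}), $Lv^{q-1}=f(1-P)/v$ and $Lv^q=pf$. Hence $L\psi_0\ge f(cp-\kappa_j)$ where $v\le\eta$, and $L\psi_0\ge f(\gamma/2-C(\eta)c)$ where $v\ge\eta$. We can thus fix $c=c(\eta,\gamma)$ such that for all large $j$
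$$
L\psi_0\ge c\quad\textrm{ in }\overline{B_1}\cap\{\rho>0\}.
$$
We also fix $\xi\in C_c^\infty(B_1)$ with $0\le\xi\le1$ and $\xi=1$ in $\overline{B_{1/2}}$. The constant $C_1\ge1$ in (\ref{bump}) then depends only on $n$ and $p$. It is important that it does not depend on $\eta$.

\vspace{1mm}
\noindent\emph{Step 3: Gain at one scale.} Let $a'\ge a/2$ and $0\le b\le a/\eta$. Let $j$ be so large that Step 2 applies and $\kappa_j<c\eta/4$, and let $t_0\le t\le t_0+\tau_j$. We claim that if the family has speed $(a',b)$ in $\overline{B_{r_j}(x^0)}$ at time $t$, then it has speed
\begin{equation}\label{gain}
\Big((1-2c\eta)a',\ b+\frac{ca'}{2C_1}\Big)\quad\textrm{ in }\overline{B_{r_j/2}(x^0)}.
\end{equation}

We rescale to the unit ball and let $w_h(x)=r_j^{1-q}h^{-1}(u^{t+h}-u^t)(x^0+r_jx)$. The hypothesis is that $w_h\ge a'v^{q-1}+b\rho-o(1)$ uniformly in $\overline{B_1}$. Let
$$
\psi=a'\psi_0+b\rho+\frac{ca'}{2C_1}\xi^2\rho.
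$$
By Step 2, (\ref{Lrho}) and (\ref{bump}), we have $L\psi\ge ca'/2-b\kappa_j>0$ where $\rho>0$.

Fix $\delta>0$. In a neighborhood of the compact set $\overline{B_1}\cap\{\rho\ge\delta\}$ the rescalings of $u^{t+h}$ converge smoothly to $u$ as $h\to0$. There $\dv(A_h\nabla w_h)=0$, where $A_h\to A$ in $C^1$. For small $h$ we thus have $\dv(A_h\nabla(\psi-w_h))>0$ on this compact set, and $\psi-w_h$ has no local maximum in $B_1\cap\{\rho>\delta\}$. On the rest of $\overline{B_1}$ we have $\xi^2\rho\le\delta$, and so $\psi-w_h\le C\delta+o(1)$ by hypothesis. This inequality therefore holds in all of $\overline{B_1}$. Since $\delta$ is arbitrary, (\ref{gain}) follows.

\vspace{1mm}
\noindent\emph{Step 4: Iteration.} We start at a large index $j$ with the speed $(a_0,b_0)=(a,0)$ from Lemma \ref{speed}, and apply (\ref{gain}) at consecutive indices. This gives the speeds
$$
a_k=(1-2c\eta)^ka,\qquad b_k=\frac{a-a_k}{4C_1\eta}.
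$$
We stop at the first $k$ with $a_k\le a/2$. Only finitely many scales have been used. So there are a ball $B$ centered at $x^0$ and a $\tau>0$ such that the family has speed $(0,b)$ in $B$ at all times in $[t_0,t_0+\tau]$, where $b=a/(8C_1\eta)$. We choose $\eta$ so that $b\ge1/\epsilon$, and shrink $B$ so that its diameter is less than $b\tau$.

Let $x\in B$, $y\in B\cap\Omega^{t_0}$, $y\ne x$, and $\sigma_0=|x-y|/b$. The continuous function
$$
\sigma\mapsto u^{t_0+\sigma}\big(y+\sigma(x-y)/\sigma_0\big),\qquad0\le\sigma\le\sigma_0,
$$
has a non-negative lower right derivative. Hence $u^{t_0+\sigma_0}(x)\ge u^{t_0}(y)>0$. Letting $y\to x^0$ proves the proposition. \qed

\section{A monotone area.}\label{sec:area}

We first show that $1-P$ detects singular points, provided that we look at a later member of the family.

\begin{lem}\label{gap}
There are $\epsilon_0,s_1>0$ with the following property. If $t,t'\in I$, $x^0\in\Sigma^t$, $0<\sigma\le s_1$, $|x-x^0|\le\sigma/(2\Lambda)$ and $v^{t'}(x)=\sigma$, then $P^{t'}(x)\le1-\epsilon_0$.
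\end{lem}
\textsl{Proof:} Note that $t'>t$, since $v^t(x)\le\sigma/2$. If the lemma is false, there is a sequence of such configurations with $\sigma\to0$ and $P^{t'}(x)\to1$. Along a subsequence, $u^t_{x^0,\sigma}$ and $u^{t'}_{x^0,\sigma}$ converge to global solutions $u_1\le u_2$, and $(x-x^0)/\sigma\to y$. We have $0\in\Gamma_1$, $P_2\le1$ and $P_2(y)=1$. By the Lipschitz bound, $v_2>0$ on the segment from $0$ to $y$.

By Lemma \ref{rigid} we may assume that $v_2=x_n+c$ in $\{x_n\ge-c\}$, where $c>0$. Then $u_1$ vanishes on $\{x_n=-c\}$, and Lemma \ref{halfspace} applies to $u_1\chi_{\{x_n>-c\}}$. So $v_1=(x_n)_+$ near the origin. By Corollary \ref{regular} the points $x^0$ are eventually regular, which is a contradiction. \qed

\vspace{2mm}
The next lemma is essentially the measure estimate of \cite{LS,ZZ}. The gradient bound gives a short proof.

\begin{lem}\label{volume}
For $t\in I$ and $0<s\le s_0/2$ we have $|\{0<v^t\le s\}|\le Cs$.
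\end{lem}
\textsl{Proof:} The function $\varphi=(1/\max(v,s)-1/s_0)_+$ is Lipschitz and has compact support in $D$. Using it as a test function gives
$$
\int_\Omega f\varphi\le\int_{\{s<v<s_0\}}\frac{fP}v\le\int_{\{s<v<s_0\}}f\Big(\frac1v+K\Big).
$$
The integrals of $f/v$ cancel, and we are left with
$$
\Big(\frac1s-\frac1{s_0}\Big)\int_{\{0<v\le s\}}f\le\Big(K+\frac1{s_0}\Big)\int_Df.
$$
\qed

\vspace{2mm}
The graphs of the functions $v^t$ fill the set
$$
\mathcal U=\{(x,\sigma)\in D\times(0,\infty);\ v^{t_1}(x)<\sigma<v^{t_2}(x)\}.
$$
For $(x,\sigma)\in\mathcal U$ we choose $t\in I$ with $v^t(x)=\sigma$ and define $\mathsf P(x,\sigma)=P^t(x)$. Two ordered $C^1$ functions that agree at $x$ have the same gradient there. So $\mathsf P$ is well defined and continuous.

\begin{prop}\label{area}
For $0<s\le s_0/6$,
$$
\iint_{\mathcal U\cap\{s<\sigma<2s\}}(1-\mathsf P)_+\,dx\,d\sigma\le Cs^2.
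$$
\end{prop}
\textsl{Proof:} Fix a smooth function $k_1$ with $k_1=1$ on $[0,1/2]$, $k_1'<0$ on $(1/2,3)$ and $k_1=0$ on $[3,\infty)$. Define functions of $u\ge0$ by
$$
k(u)=k_1\big((qu)^{1/q}/s\big),\qquad H=k^q,\qquad F(u)=\int_0^uk^{q-1},
$$
and let $z^t=F(u^t)$. Since $(F')^{p-1}=k$, we have in $\Omega^t$
$$
\Delta_pz^t=m^t,\qquad\textrm{where}\quad m^t=fk(u^t)+k'(u^t)|\nabla u^t|^p.
$$
For $t<t'$ the function $z^{t'}-z^t$ is $C^1$, is supported in $E$ and vanishes outside $\Omega^{t'}$. By convexity and an integration by parts,
$$
\frac1p\int_D|\nabla z^t|^p-\frac1p\int_D|\nabla z^{t'}|^p\ge\int_D\Delta_pz^{t'}\,(z^{t'}-z^t)=\int_Dm^{t'}(z^{t'}-z^t).
$$
We add these inequalities over a partition of $I$ and let the mesh tend to zero. The function $m^t(x)$ is continuous on $E\times I$, and $z^t(x)$ is continuous and non-decreasing in $t$. Therefore
\begin{equation}\label{stieltjes}
\int_D\int_Im^t(x)\,d_tz^t(x)\,dx\le\frac1p\int_DH(u^{t_1})|\nabla u^{t_1}|^p.
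\end{equation}

In the inner integral we use $u=u^t(x)$ as variable. Since $|\nabla u^t|^p=qfu\mathsf P$,
$$
m^tF'(u)=f\left(H+uH'\mathsf P\right)=f\,(uH)'+fu|H'|\,(1-\mathsf P).
$$
The integral of $(uH)'$ is at least $-u^{t_1}H(u^{t_1})$. So (\ref{stieltjes}) and Lemma \ref{volume} give
$$
\int_D\int_{u^{t_1}}^{u^{t_2}}fu|H'|(1-\mathsf P)\,du\,dx\le\int_D\Big(\frac1p|\nabla u^{t_1}|^p+fu^{t_1}\Big)H(u^{t_1})\le Cs^{q+1}.
$$
Here we used that the last integrand is at most $Cs^q$ and vanishes outside $\{0<v^{t_1}<3s\}$.

In terms of $\sigma=(qu)^{1/q}$, the measure $u|H'|\,du$ is supported in $[s/2,3s]$. It is at most $Cs^{q-1}d\sigma$, and it is at least $cs^{q-1}d\sigma$ on $(s,2s)$. By (\ref{Pbound}) we have $1-\mathsf P\ge-3Ks$ on its support. The negative part of $1-\mathsf P$ thus contributes at most $Cs^{q+1}$ to the left hand side, and the proposition follows. \qed

\vspace{2mm}
{\bf Remark:} If $\Gamma^t$ is smooth, then $s^{-q-1}\int_D(\frac1p|\nabla u^t|^p+fu^t)H(u^t)$ tends to a weighted area of $\Gamma^t$ as $s\to0$. This is the area that we referred to in the introduction.

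\section{Generic regularity.}\label{sec:generic}

\begin{thm}\label{MainResult}
Let $1<p<\infty$ and let $u^t$ be an increasing family, with free boundaries $\Gamma^t$ and singular sets $\Sigma^t$.
\begin{enumerate}
\item For every $t$ the set $\Sigma^t$ is compact and $\Gamma^t\setminus\Sigma^t$ is a $C^\infty$ hypersurface.
\item If $J\subset(0,1)$ is compact and $\Sigma_J=\bigcup_{t\in J}\Sigma^t$, then $|\{\dist(\cdot,\Sigma_J)<s\}|\le Cs$ for $0<s<1$.
\item $\H^{n-2}(\Sigma^t)=0$ for almost every $t$.
\end{enumerate}
In particular, if $n=2$ then $\Gamma^t$ is smooth for almost every $t$.
\end{thm}
\textsl{Proof:} Since $g^t>0$, the set $\Gamma^t$ is compact. The first statement now follows from Corollary \ref{regular}.

Choose $I=[t_1,t_2]$ with $J\subset(t_1,t_2)$. It is enough to prove the second statement for small $s$. Let $x^0\in\Sigma^t$, $t\in J$, and $|x-x^0|<s/(2\Lambda)$. Then $v^{t_1}(x)\le v^t(x)\le s/2$. By (\ref{lift}) we have $v^{t_2}(x)\ge2s$ if $s$ is small, uniformly in $t\in J$. So $(x,\sigma)\in\mathcal U$ for all $\sigma\in(s,2s)$, and $1-\mathsf P(x,\sigma)\ge\epsilon_0$ by Lemma \ref{gap}. Proposition \ref{area} gives
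$$
\epsilon_0\,s\,\big|\{\dist(\cdot,\Sigma_J)<s/(2\Lambda)\}\big|\le Cs^2,
$$
which is the second statement. It implies that $\Sigma_J$ can be covered by $Cs^{1-n}$ balls of radius $s$.

For $x\in\Sigma_J$ let $T(x)$ be the unique $t\in J$ with $x\in\Sigma^t$. Fix $\epsilon>0$ and define
$$
S_k=\left\{x^0\in\Sigma_J;\ T(x)\le T(x^0)+\epsilon|x-x^0|\ \textrm{ for all }x\in\Sigma_J\cap B_{1/k}(x^0)\right\}.
$$
By Proposition \ref{clean} the sets $S_k$ increase to $\Sigma_J$.

Let $s=1/l$, where $l>2k$ is an integer, and cover $\Sigma_J$ by at most $Cs^{1-n}$ balls of radius $s$. For each such ball $B$, the set $T(S_k\cap B)$ lies in an interval of length $2\epsilon s$. Let $N_{k,l}(t)$ be the number of these intervals that contain $t$. Then $S_k\cap\Sigma^t$ is covered by $N_{k,l}(t)$ balls of radius $s$, and
$$
\int_Jl^{2-n}N_{k,l}(t)\,dt\le C\epsilon.
$$
Hausdorff outer measure is continuous along increasing unions. Hence, for $t\in J$,
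$$
\H^{n-2}(\Sigma^t)=\lim_{k\to\infty}\H^{n-2}(S_k\cap\Sigma^t)\le C\liminf_{k\to\infty}\,\liminf_{l\to\infty}\,l^{2-n}N_{k,l}(t).
$$
By Fatou's lemma, used twice, the integral over $J$ of the right hand side is at most $C\epsilon$. Since $\epsilon$ and $J$ are arbitrary, $\H^{n-2}(\Sigma^t)=0$ for almost every $t$. When $n=2$ this means that $\Sigma^t$ is empty. \qed

\vspace{2mm}
In a Lipschitz domain, (\ref{main}) has a unique solution in $C(\overline D)$ for every continuous $g\ge0$. By comparison, this solution depends continuously on $g$.

\begin{cor}
Let $D\subset\R^2$ be a bounded Lipschitz domain and $1<p<\infty$. Among the positive functions in $C(\partial D)$ there is an open and dense set of boundary values for which the free boundary has no singular points. For these boundary values it is a finite union of disjoint, closed $C^\infty$ curves.
\end{cor}
\textsl{Proof:} Density follows from Theorem \ref{MainResult}, applied to $g+t$. Suppose that $g_j\to g>0$ uniformly and that each $u_j$ has a singular point $x^j$. These points stay in a compact subset of $D$, so a subsequence converges to a point of $\Gamma$. This point is singular by Corollary \ref{regular}. The set is therefore open. Finally, a free boundary without singular points is a compact one-dimensional manifold. \qed

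\end{document}
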